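\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\op}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\erfc}{erfc}

\title{Linear stability of electron holes in a Maxwellian plasma}
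\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stability of solitary waves (electron holes) in a one-dimensional collisionless plasma is considered. These equilibria are neither periodic nor monotone, and their linearised energy is indefinite. It is shown that small standing holes in a Maxwellian plasma with a nearly linear trapped distribution, Schamel's classical holes among them, are spectrally stable on the whole line. Moreover, the field excited by a localised pulse is Landau damped, up to a displacement of the hole. No symmetry is imposed on the perturbations. The proof approximates a family of dielectric operators uniformly up to the continuous spectrum. Undamped oscillations of the limit problem are excluded by continuing them analytically to a complex pole of the potential.
\end{abstract}

\tableofcontents

\section{Introduction}
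\subsection{Overview}
We prove the linear stability of a class of solitary waves in a collisionless plasma. In one dimension, with the ions forming a fixed uniform background, the Vlasov-Maxwell system reduces to the Vlasov-Poisson system together with Amp\`ere's law:
\begin{equation}\label{eq:vm}
\partial_tf+v\partial_xf-E\partial_vf=0,\qquad \partial_xE=1-\int f\,dv,\qquad \partial_tE=\int vf\,dv,
\end{equation}
where $x,v\in\R$. An \emph{electron hole} of amplitude $\psi>0$ is a steady solution
\begin{equation}\label{eq:hole}
f^0=\mu(e)\ge0,\qquad E^0=-\phi',\qquad e=\tfrac12v^2-\phi(x),
\end{equation}
whose potential $\phi$ is even and decreases from $\phi(0)=\psi$ to $0$ as $|x|\to\infty$. Electrons with $e>0$ are \emph{passing} and those with $e<0$ are \emph{trapped}. Holes are the solitary members of the family of waves found by Bernstein, Greene and Kruskal (BGK) \cite{BGK}. Satellites observe them throughout space plasmas, and they persist for very long times in simulations \cite{Hut}. The standard example is due to Schamel \cite{Sch79}:
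\begin{equation}\label{eq:schamel}
\mu(e)=(2\pi)^{-1/2}\ee^{-e}\quad(e\ge0),\qquad \mu(e)=(2\pi)^{-1/2}\ee^{\gamma e}\quad(e\le0),\qquad\gamma>0.
\end{equation}

\begin{problem}\label{prob}
\emph{Does \eqref{eq:vm} have linearly stable solitary waves? In particular, are Schamel's holes stable?}
\end{problem}

This is a basic case of the problem that Ben-Artzi and Holding \cite[Section 6]{BH1} single out as outstanding, namely the stability of plasmas that are neither periodic nor monotone. Indeed, Poisson's equation gives $\iint\mu'(\phi')^2\,dv\,dx=\int(\phi'')^2dx$, so $\mu$ can never be decreasing. In \cite{BH1,BH2} a growing mode $\ee^{\lambda t}$ is found by following a self-adjoint family $\op M^\lambda$ along the real $\lambda$ axis. To prove stability one has to invert such a family in the entire half-plane $\re\lambda>0$, whose boundary consists of continuous spectrum.

\subsection{The main result}
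Operators are written in calligraphic letters. We write $\norm{\cdot}$ and $\ip{\cdot}{\cdot}$ for the norm and inner product of $L^2(\R)$, and $\jx=(1+x^2)^{1/2}$. We set $\C_+=\{\re\lambda>0\}$ and $\overline\C_+=\{\re\lambda\ge0\}\cup\{\infty\}$. The relation $a\asymp b$ means that $a/b$ lies between two positive constants.

We consider holes \eqref{eq:hole} with the following properties, where $\delta>0$.

\medskip
\textbf{i) Maxwellian background:} $\mu(e)=(2\pi)^{-1/2}\ee^{-e}$ for $e\ge0$.

\medskip
\textbf{ii) Trapped electrons:} $\mu$ is continuous at $0$, is of class $C^4$ on $[-\psi,0]$, and $\mu'(0^-)>0$.

\medskip
\textbf{iii) Smallness:} $\psi\le\delta$, and $\psi^j|\mu^{(j+1)}|\le\delta\mu'(0^-)$ on $[-\psi,0]$ for $j=1,2,3$.

\medskip
The last condition says that $\mu$ is nearly linear over the short range of trapped energies. Schamel's holes of small amplitude satisfy (i)--(iii), see Section \ref{sec:application}.

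\paragraph{The Linearised System.} In the presence of an external field $F(t,x)$, first order perturbations obey
\begin{equation}\label{eq:lin}
\partial_tf+\op Df=\mu'v\,(E+F),\qquad \partial_tE=\int vf\,dv,\qquad\op D=v\partial_x+\phi'\partial_v.
\end{equation}
Gauss' law is propagated by \eqref{eq:lin}, and we shall not need to impose it. For $F=0$ we write \eqref{eq:lin} as $\partial_t(f,E)=\op L(f,E)$ in the space
\[
\mathfrak H=L^2(\R^2,|\mu'|^{-1}dx\,dv)\oplus L^2(\R).
\]
Since $\int|\mu'|v^2dv$ is bounded, $\op L$ is a bounded perturbation of a skew-adjoint operator, and it generates a group. Our main result answers Problem \ref{prob} at small amplitude.

\begin{theorem}\label{thm:main}
There exists $\delta>0$ such that every electron hole satisfying (i)--(iii) has the following properties.
\begin{enumerate}
\item The spectrum of $\op L$ lies on the imaginary axis. For every $\nu>0$ we have $\norm{\ee^{t\op L}}_{\mathfrak H\to\mathfrak H}\le C_\nu\ee^{\nu|t|}$.
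\item Let $F\in C_c^\infty((0,\infty)\times\R)$ and let $(f,E)$ solve \eqref{eq:lin} with zero initial data. Write $E(t)=X(t)\phi''+R(t)$ with $\int R\phi''dx=0$. Then
\[
\norm{\jx^{-1}R(t)}+|\ddot X(t)|
\]
tends to zero as $t\to\infty$, and belongs to $L^3(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The term $X\phi''$ is the change in $E^0$ when the hole is shifted by $X$. Thus, after the pulse, the field locally regains its original shape and the acceleration of the hole dies out.
\end{remark}

\paragraph{A Simpler Case: Zero Amplitude.} As $\delta\to0$ the profile $\phi/\psi$ tends to $s_0=\sech^4(x/4)$, and the passing electrons act only through Debye screening. Let $b_0=15/(16\sqrt2)$, $\op D_0=v\partial_x+s_0'\partial_v$, and
\[
\op Y=(1-\partial_x^2)^{-1},\qquad
\op T_0^\lambda E=b_0\int_{v^2<2s_0(x)}v\,(\lambda^2-\op D_0^2)^{-1}(vE)\,dv,\quad\lambda\in\C_+.
\]
The family $\op T_0^\lambda$ has a norm continuous extension to $\overline\C_+$ (Lemma \ref{lem:trapped}). The limit problem is
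\begin{equation}\label{eq:limit}
E=(1-\op Y)\op T_0^\lambda E,\qquad E\in L^2(\R).
\end{equation}

\begin{theorem}\label{thm:limit}
If $\re\lambda\ge0$ and $E\neq0$ solves \eqref{eq:limit}, then $\lambda=0$ and $E$ is a multiple of $s_0''$.
\end{theorem}

We prove this first and deduce Theorem \ref{thm:main} from it.

\subsection{Discussion}
The physical literature on Problem \ref{prob} includes the formalism of Lewis and Symon \cite{LS} and Schamel's approximate analysis \cite{Sch82}; we refer to Hutchinson's review \cite{Hut}. The picture behind \eqref{eq:limit}, in which a hole is a self-attracting system with a screened interaction, is found in Dupree \cite{Dup}. Rigorous work on solitary waves has concerned their existence \cite{STZ} and their instability: Guo and Strauss \cite{GS} showed that they inherit the instability of the plasma at infinity. The criteria of \cite{BH2} for non-monotone equilibria on unbounded domains also give instability.

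More is known in the periodic setting. Lin \cite{Lin} proved instability under perturbations of twice the period. Guo and Lin \cite{GL} constructed small waves that are stable to perturbations of the same period, with $\mu$ constant on the trapped region. The result closest to ours is that of Bian, Grenier, Huang and Pausader \cite{BGHP}, who determine the linear stability of generic small periodic waves and prove damping up to modulation. They too study a dielectric operator. Their waves bifurcate from a marginally stable homogeneous state, and only two Fourier modes are critical. Damping for inhomogeneous states is also proved in \cite{Des,HM}, with a non-uniform ion background, and a scattering theory for two species is developed in \cite{Wed}. Embedded eigenvalues are excluded in \cite{HM} with the help of a small parameter. To our knowledge, Theorem \ref{thm:main} is the first stability theorem for a solitary wave of \eqref{eq:vm}.

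There are three difficulties. The first is that a small hole is not a weak perturbation of the Maxwellian. The slope of $\mu$ on the trapped region is of order $\psi^{-1/2}$, and \eqref{eq:limit} is an infinite-dimensional problem with no small parameter. Trapped and passing electrons enter the linearised energy with opposite signs, so an undamped oscillation of \eqref{eq:limit} could become a growing mode when $\psi>0$. We must therefore treat imaginary $\lambda$. An oscillation has to decouple from each of infinitely many resonant orbits. Using complex dilations, an idea of Aguilar and Combes \cite{AC}, we show that it then decouples from \emph{all} trapped orbits. This turns out to be incompatible with the pole of $s_0$ at $x=2\pi i$.

The second difficulty is the plasma frequency, at which long waves are undamped. On the line an arbitrarily weak perturbation can pull an eigenvalue out of such a threshold. The third is the translation mode at $\lambda=0$. Both are handled by the exact identity \eqref{eq:kohn}, which describes a rigid displacement of all the electrons. At the plasma frequency it is a classical counterpart of Kohn's theorem \cite{Kohn}. Near $\lambda=0$ it expresses the momentum balance used by Hutchinson and Zhou \cite{HZ}. At the remaining frequencies we use compactness to turn strong convergence into norm convergence, as is done in \cite{BH1}.

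\begin{remark}
Theorem \ref{thm:main} is a linear statement about small holes at rest relative to the electrons. We prove nothing about nonlinear stability, or about large or moving holes. Transverse perturbations and ion motion lie outside the model \eqref{eq:vm}, and both can destabilise holes \cite{Hut}.
\end{remark}

Section \ref{sec:prelim} rescales the problem and introduces the family $\op M^\lambda$. Section \ref{sec:approx} approximates its parts uniformly in $\lambda$. Theorem \ref{thm:limit} is proved in Section \ref{sec:limit}, and Theorem \ref{thm:main} in Section \ref{sec:proof}. Section \ref{sec:application} treats Schamel's holes.

\section{Preliminary results}\label{sec:prelim}
Set $\eps=\sqrt\psi$ and measure $t,v,f,E$ in units of $\eps^{-1},\eps,\eps,\eps^2$. We keep the same letters for the rescaled quantities. The equations retain their form, with ion density $\eps^{-2}$ and potential $s=\phi/\psi$. The plasma frequency is now $1/\eps$, and
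\[
\mu'(e)=-\frac{\eps}{\sqrt{2\pi}}\ee^{-\eps^2e}\quad(e>0),\qquad \mu'(e)=:b(e)\quad(-1\le e<0).
\]
By (iii), $b=b(0)(1+O(\delta))$ in $C^3[-1,0]$. From now on $\delta$ is small and $o(1)$ refers to $\delta\to0$. Constants $c,C>0$ are independent of the hole and of $\lambda$ unless stated otherwise.

\begin{lemma}\label{lem:shape}
We have $b\to b_0$ in $C^3$, and
\begin{equation}\label{eq:shape}
(s')^2=s^2(1-\sqrt s)\,m(\sqrt s)^{-2},
\end{equation}
where $m(0)=1$ and $m\to1$ in $C^2[0,1]$. Consequently $s\asymp\ee^{-|x|}$, $|s'|+|s''|\le Cs$, and $s''\to s_0''$ in $L^2$.
\end{lemma}
\begin{proof}
Poisson's equation reads $s''=N(s)$, where $N(0)=0$ and
\[
N'(s)=-\int\mu'\,dv=\ee^{\eps^2s}\erfc(\eps\sqrt s)-\sqrt{2s}\int_0^1\frac{b(-sy)}{\sqrt{1-y}}\,dy.
\]
Hence $(s')^2=s^2\Pi(\sqrt s)$, where
\begin{equation}\label{eq:Pi}
\Pi(t)=2\int_0^1(1-y)N'(t^2y)\,dy=1-\frac{b(0)}{b_0}\,t+(1+b(0))\,o(1)\quad\text{in }C^3[0,1].
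\end{equation}
We have $\Pi(0)=1$, and $\Pi(1)=0$ because $s(0)=1$ and $s'(0)=0$. This gives $b(0)\to b_0$ and \eqref{eq:shape}. The rest follows by integrating \eqref{eq:shape}.
\end{proof}

Let $\lambda\in\C_+$. The equation $(\lambda-\op L)(f,E)=(f_1,E_1)$ is equivalent to
\begin{equation}\label{eq:resolvent}
f=(\lambda+\op D)^{-1}(\mu'vE+f_1),\qquad \lambda\op M^\lambda E=E_1+\int v(\lambda+\op D)^{-1}f_1\,dv,
\end{equation}
where the \emph{dielectric operator} is
\begin{equation}\label{eq:M}
\op M^\lambda E=E-\frac1\lambda\int\mu'v(\lambda+\op D)^{-1}(vE)\,dv=E-\int\mu'v(\lambda^2-\op D^2)^{-1}(vE)\,dv.
\end{equation}
The two expressions agree because $\op D$ reverses parity in $v$. Separating passing from trapped electrons, we write $\op M^\lambda=1+\op P^\lambda-\op T^\lambda$.

On an orbit of energy $e$ the speed is $v(x)=\sqrt{2(e+s(x))}$, and $\op D$ is differentiation with respect to time. Let $\tau_0$ be the travel time between $x$ and $y$, that is, the integral of $1/v$ from $\min(x,y)$ to $\max(x,y)$. If $e<0$, let $\tau_1$ and $\tau_2$ be the times from the left turning point to $\min(x,y)$ and from $\max(x,y)$ to the right turning point. Then $\Theta=\tau_0+\tau_1+\tau_2$ is half the period. Functions that are odd in $v$ satisfy Dirichlet conditions at the turning points. The kernels of $\op P^\lambda$ and $\op T^\lambda$ are therefore
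\begin{align}
\op P^\lambda(x,y)&=-2\int_0^\infty\mu'(e)G_e(x,y)\,de,& G_e&=\frac{\ee^{-\lambda\tau_0}}{2\lambda},\label{eq:P}\\
\op T^\lambda(x,y)&=2\int_{-\min(s(x),s(y))}^0b(e)G_e(x,y)\,de,& G_e&=\frac{\sinh\lambda\tau_1\,\sinh\lambda\tau_2}{\lambda\sinh\lambda\Theta}.\label{eq:T}
\end{align}
Both are symmetric in $x,y$. For a fixed hole and fixed $\lambda\in\C_+$, the first decays faster than any power of $|x-y|$. The second is $O(\min(s(x),s(y)))$, since $\Theta$ is bounded below (see \eqref{eq:Theta}). In particular $\op M^\lambda$ also acts on bounded functions.

\begin{lemma}\label{lem:basic}
For $\lambda\in\C_+$ the operator $\op M^\lambda$ is Fredholm of index zero on $L^2(\R)$, and
\begin{equation}\label{eq:kohn}
\op M^\lambda(\lambda^2-s'')=\lambda^2+\eps^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
As $\op D$ is skew-adjoint and $\mu'<0$ for passing electrons, $\re\ip{\lambda\op P^\lambda E}{E}\ge0$. So $1+\op P^\lambda$ is invertible, while $\op T^\lambda$ is Hilbert-Schmidt. Next, $\op D^2v=vs''$, so that $v(\lambda^2-s'')=(\lambda^2-\op D^2)v$. The left side of \eqref{eq:kohn} is thus $\lambda^2-s''-\int\mu'v^2dv$. Finally $-\int\mu'v^2dv=\int\mu\,dv=\eps^{-2}+s''$.
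\end{proof}

\section{Constructing approximations}\label{sec:approx}
Let $\op A^\lambda$ be the operator $1+\op P^\lambda$ with $s$ replaced by $0$, and define $\op V^\lambda$ by
\[
\op M^\lambda=\op A^\lambda+\op V^\lambda-\op T^\lambda.
\]
We set $\zeta=\eps\lambda$ and $h=|\zeta^2+1|^{1/2}$, so that $h$ vanishes at the plasma frequency. For $\kappa\neq0$ define
\[
\norm E_\kappa^2=\int\Big(1+\frac1{k^2+|\kappa|^2}\Big)|\widehat E(k)|^2dk,
\]
and let $\norm\cdot_\kappa^*$ be the dual norm. Thus $\norm E_\kappa^*\le\norm E\le\norm E_\kappa$.

\subsection{The homogeneous plasma}
\begin{lemma}\label{lem:hom}
The operator $\op A^\lambda$ is invertible for $\lambda\in\C_+$, and there is $h_0\in(0,\frac12)$ such that the following hold.
\begin{enumerate}
\item If $h\ge h_0$ then $\norm E_\zeta\le C\norm{\op A^\lambda E}_\zeta^*$. Moreover $(\op A^\lambda)^{-1}\to1-\op Y$ strongly in $L^2$ as $\zeta\to0$.
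\item If $h\le h_0$ then $\norm{\jx^{-1}(\op A^\lambda)^{-1}Q}\le Ch^{-5/4}\norm{\jx^2Q}$. The factor $h^{-5/4}$ may be omitted if $\int Q\,dx=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi$ be the standard Gaussian density. Then $\op A^\lambda$ is the Fourier multiplier with symbol
\[
d(k,\zeta)=1+\zeta^{-2}\,\Xi(k^2/\zeta^2),\qquad \Xi(y)=\int\frac{w^2\varphi(w)}{1+yw^2}\,dw.
\]
Tilting the path of integration shows that $\Xi$ extends smoothly from each of the half-planes $\pm\im y>0$ to its closure, with $\Xi(0)=1$ and $\Xi'(0)=-3$. The function $y\,\Xi(y)=1-\int(1+yw^2)^{-1}\varphi\,dw$ tends to $1$ at infinity. It is positive for $y>0$ and non-real for all other $y\ne0$; on the negative axis this is Plemelj's formula. So $d\notin(-\infty,0]$ for $\zeta\in\C_+$. Since $d\to1$ as $|k|\to\infty$, $\op A^\lambda$ is invertible.

\emph{1)} By the above, $(k^2+|\zeta|^2)(d-1)$ is homogeneous of degree zero, and it is continuous and nonzero on the closed hemisphere $k^2+|\zeta|^2=1$, $\re\zeta\ge0$. It is negative only when $k=0$ and $\zeta$ is imaginary. So $d$ vanishes only at $(k,\zeta)=(0,\pm i)$. By compactness, $|d|\asymp1+(k^2+|\zeta|^2)^{-1}$ outside any neighbourhood of these points. Also $1/d\to k^2/(1+k^2)$ for $k\ne0$ as $\zeta\to0$.

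\emph{2)} Choose $k_0$ and then $h_0$ small. On $|k|\le k_0$ we have $\partial_kd=k/a(k)$, where $a$ is close to $-1/6$ and bounded in $C^1$. In particular $\re d$ is a monotone function of $k^2$ with derivative close to $-3$. Hence the principal branch of $\log d$ is bounded in $L^4(-k_0,k_0)$. Let $\chi$ be a smooth cutoff supported in $(-k_0,k_0)$ and equal to $1$ for $|k|\le k_0/2$. The symbol $(1-\chi)/d$ is bounded, so it remains to estimate $\chi\widehat Q/d$ in $H^{-1}(dk)$. Recall that multiplication by $H^1$ functions preserves this space.

The function $\chi k/d=\chi a\,\partial_k\log d$ is bounded in $H^{-1}$. If $\widehat Q(0)=0$, then $\norm{\widehat Q/k}_{H^1}\le C\norm{\jx^2Q}$ by Hardy's inequality. This proves the last claim. For general $Q$, write $\chi=\chi_1+\chi_2$ using a cutoff at scale $h$, with $\chi_1$ supported in $|k|\le h/4$ and $\chi_2$ in $|k|\ge h/8$. On the support of $\chi_1$ we have $|d|\ge ch^2$, so $\norm{\chi_1/d}_{L^1}\le C/h$. With $g=a\chi_2/k$ we have
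\[
\chi_2/d=\partial_k(g\log d)-g'\log d,\qquad\norm g_{L^4}+\norm{g'}_{L^{4/3}}\le Ch^{-5/4}.
\]
As $L^1\subset H^{-1}$, we obtain $\norm{\chi/d}_{H^{-1}}\le Ch^{-5/4}$.
\end{proof}

\subsection{Passing electrons}
\begin{lemma}\label{lem:passing}
The following hold uniformly for $\lambda\in\C_+$.
\begin{enumerate}
\item $\norm{\op V^\lambda E}_\zeta^*\le C\eps\norm E_\zeta$.
\item If $\frac12\le|\zeta|\le2$ then $\norm{\jx^2\op V^\lambda E}\le o(1)\norm{\jx^{-1}E}$.
\item If $|\lambda|\le1$ then $\norm{\op V^\lambda1}_\zeta^*\le C\eps|\lambda|^{-1/2}$ and $\norm{(\op V^\lambda1)'}_{L^\infty}\le C\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
By conjugation we may assume $\im\lambda\ge0$. For $0\le\arg e\le\pi/4$ we have $0\le\arg v\le\pi/8$, and so $\re(\lambda/v)\ge0$. We may therefore rotate the path in \eqref{eq:P} to $e=\frac12w^2\ee^{i\pi/4}$, $w>0$. We mark quantities computed with $s=0$ by the index $\infty$. Then
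\begin{equation}\label{eq:rotated}
\op V^\lambda=\int_0^\infty(G-G_\infty)\,\varpi(w)\,dw,\qquad|\varpi(w)|\le C\eps w\,\ee^{-\eps^2w^2/3},
\end{equation}
where $G=g/(2\lambda)$ and $g=\ee^{-\lambda\tau_0}$. On this path $|v|\ge w$. Put $\kappa=|\lambda|/w$ and $L=C\log(2+1/w)$, with $C$ so large that $s\le w^2$ for $|x|\ge L$. For such $x$ we have $\arg v\ge c$ and $|v|\le Cw$, hence $\re(\lambda/v)\ge c\kappa$. Therefore
\begin{equation}\label{eq:g}
|g|\le\exp\big(-c\kappa(|x-y|-2L)_+\big),\qquad\sup_y\int|g|\,dx\le C(L+1/\kappa),
\end{equation}
and the same bounds hold for $g_\infty$.

\emph{1)} We claim that
\begin{equation}\label{eq:orbit}
|\ip{(G-G_\infty)E}{\tilde E}|\le\frac{CL}{w(1+w^2)}\norm E_\kappa\norm{\tilde E}_\kappa.
\end{equation}
Since $\norm E_\kappa\le(1+\eps w)\norm E_\zeta$, the first assertion follows from \eqref{eq:orbit} and \eqref{eq:rotated}.

For bounded $w$ we estimate $G$ and $G_\infty$ separately. If $\kappa\ge1$, Schur's test and \eqref{eq:g} bound their norms on $L^2$ by $CL/|\lambda|\le CL/w$. If $\kappa\le1$, write $E=E_1'+\kappa E_2$ with $\norm{E_j}\le\norm E_\kappa$, do the same for $\tilde E$, and integrate by parts. The kernels $\kappa^2G$, $\kappa\partial_xG$, $\kappa\partial_yG$ and $\partial_x\partial_yG$ are bounded by $\kappa|g|/w$, except that the last also contains the operator of multiplication by $1/v$. Schur's test again gives $CL/w$.

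For large $w$ we use that $G$ is the inverse of $-\partial_xv\partial_x+\lambda^2/v$. Give $H^1$ the norm $(\norm{p'}^2+\kappa^2\norm p^2)^{1/2}$, whose dual norm is at most $\norm\cdot_\kappa$. As $\arg(\lambda/v_\infty)\in[-\pi/8,3\pi/8]$, we have $|v_\infty k^2+\lambda^2/v_\infty|\asymp w(k^2+\kappa^2)$. So $G_\infty:H^{-1}\to H^1$ has norm at most $C/w$. Since $v/v_\infty=1+O(w^{-2})$, the two differential operators differ by at most $C/w$ as maps $H^1\to H^{-1}$. The Neumann series bounds $G-G_\infty$ by $Cw^{-3}$, which proves \eqref{eq:orbit}.

\emph{2)} Put $w_1=\eps w$. Then $\kappa\asymp1/w_1$, $L\le C\log(2+1/w_1)$ and $|\varpi/\lambda|\,dw\le Cw_1\ee^{-w_1^2/3}dw_1$. Let $\Delta$ be the distance from $0$ to the segment joining $x$ and $y$. From $|1/v-1/v_\infty|\le Csw^{-3}$ we get
\[
|g-g_\infty|\le C\exp\big(-c(|x-y|-2L)_+/w_1\big)\min\big(1,\eps^2w_1^{-3}\ee^{-\Delta}\big).
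\]
Note that $|x|,|y|\le\Delta+|x-y|$. So the $L^2(\R^2)$ norm of $\jx^2\langle y\rangle(g-g_\infty)$ is bounded by a polynomial in $w_1$ and $|\log w_1|$, and for each $w_1$ it tends to zero with $\eps$, uniformly in $\lambda$. The assertion follows by dominated convergence.

\emph{3)} We have $G(1/v)=\lambda^{-2}$ and $G_\infty1=v_\infty\lambda^{-2}$. Hence $(G-G_\infty)1=G(1-v_\infty/v)$, where
\[
\norm{1-v_\infty/v}_{L^1}\le C\int\min(1,sw^{-2})\,dx\le\frac{CL}{1+w^2}.
\]
Since $|\partial_xG|\le|g|/w\le1/w$, the bound on $(\op V^\lambda1)'$ follows from \eqref{eq:rotated}. For the other bound we use $\norm p_\zeta^*\le\norm{p'}+|\zeta|\norm p$, $|\zeta G|\le\eps|g|$ and \eqref{eq:g}:
\[
\norm{\op V^\lambda1}_\zeta^*\le C\eps\int_0^\infty\ee^{-\eps^2w^2/3}(1+\eps w)\frac L{1+w^2}\Big(L+\frac w{|\lambda|}\Big)^{1/2}dw\le C\eps|\lambda|^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Trapped electrons}
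Define the coordinates $z$ and $\eta$ by $z=s^{-1/2}=1+\eta^2$, where $\eta$ has the sign of $x$. By \eqref{eq:shape}, $dx=4m(1/z)z^{-1/2}d\eta$, and $\langle\eta\rangle\asymp\ee^{|x|/4}$. Label the trapped orbits by $\alpha=(-e)^{-1/2}>1$. On such an orbit,
\begin{equation}\label{eq:j}
\eta=\sqrt{\alpha-1}\,\sin\theta,\qquad\frac{dx}v=j\,d\theta,\qquad j=2\sqrt2\,m(1/z)\,\alpha\sqrt{\frac z{\alpha+z}},
\end{equation}
where $|\theta|\le\pi/2$ and $z=\cos^2\theta+\alpha\sin^2\theta$. At fixed $\theta$,
\begin{equation}\label{eq:dj}
\alpha\partial_\alpha\log j=1+\frac{\alpha\sin^2\theta}{2z}-\frac{\alpha(1+\sin^2\theta)}{2(\alpha+z)}+o(1)\in[\tfrac13,2],
\end{equation}
and $(\alpha\partial_\alpha)^2\log j$ is bounded. Hence $\Theta(\alpha)=\int j\,d\theta$ satisfies
\begin{equation}\label{eq:Theta}
\Theta\asymp\alpha,\qquad\Theta'\asymp1,\qquad|\Theta''|\le C/\alpha.
\end{equation}
At fixed $\eta$, the increments of $\theta$ satisfy
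\begin{equation}\label{eq:holder}
|\Delta\theta|\le C|\Delta\log(\alpha-1)|^{1/2}.
\end{equation}
We shall use the Plemelj-Privalov theorem in the following form. The Cauchy integral of a H\"older function on a line, supported in a segment of bounded length, is bounded by a multiple of its H\"older norm, and is continuous up to the line from either side.

\begin{lemma}\label{lem:trapped}
The kernel $\op T^\lambda(x,y)$ extends to a continuous function of $\lambda\in\overline\C_+$ and $(x,y)\neq(0,0)$, which vanishes at $\lambda=\infty$. With $\eta_*=\max(|\eta(x)|,|\eta(y)|)$,
\begin{equation}\label{eq:Tbound}
|\op T^\lambda(x,y)|\le C\big(1+\eta_*^{-1/2}\big)\langle\eta_*\rangle^{-2}.
\end{equation}
The same holds for $\op T_0^\lambda$. In the Hilbert-Schmidt norm with any polynomial weights in $x$ and $y$, the family $\op T_0^\lambda$ is continuous on $\overline\C_+$, and $\op T^\lambda\to\op T_0^\lambda$ uniformly in $\lambda$ as $\delta\to0$.
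\end{lemma}
\begin{proof}
Let $\vartheta_x$ be $\pi/\Theta$ times the travel time from the left turning point to $x$. We expand $G_e$ in a sine series and use the variable $l=\log\Theta$. This gives
\begin{equation}\label{eq:series}
\op T^\lambda(x,y)=\sum_{n\ge1}\frac1{n^2}\int_\R\frac{g_n(l)\,dl}{1+(\lambda/n\pi)^2\ee^{2l}},\qquad g_n=\frac{4b\,\Theta}{\pi^2}\frac{de}{dl}\sin n\vartheta_x\sin n\vartheta_y,
\end{equation}
where $g_n=0$ for $\alpha<1+\eta_*^2$. The function $g_n$ is continuous, because one of the sines vanishes at $\alpha=1+\eta_*^2$. By \eqref{eq:Theta}, $b\,\Theta\,de/dl$ and its derivative in $l$ are $O(1/\alpha)$. By \eqref{eq:dj} and \eqref{eq:holder}, $\vartheta_x$ and $\vartheta_y$ are $\frac12$-H\"older in $l$ with constant $C(1+\eta_*^{-1})$. Using $|\Delta\sin n\vartheta|\le2|n\Delta\vartheta|^{1/2}$ we find
\[
\norm{g_n}_{L^1}+\norm{g_n}_{C^{1/4}}\le Cn^{1/2}\big(1+\eta_*^{-1/2}\big)\langle\eta_*\rangle^{-2}.
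\]
The factor multiplying $g_n$ in \eqref{eq:series} is the translate of $(1+\ee^{2l})^{-1}$ by $\log(\lambda/n\pi)$. On the strip $|\im l|\le\pi/2$ this function is bounded, apart from simple poles at $\pm i\pi/2$. By the Plemelj-Privalov theorem the integral is bounded by $C(\norm{g_n}_{L^1}+\norm{g_n}_{C^{1/8}})$. It is continuous on $\overline\C_+$ and vanishes at infinity, as one sees by approximating $g_n$ in this norm by functions of compact support.

Each $g_n$ depends continuously on $(x,y)$ and converges as $\delta\to0$. This holds pointwise in $l$, and hence in $L^1\cap C^{1/8}$ by the bounds above. Since $\sum n^{-3/2}<\infty$ and the right side of \eqref{eq:Tbound} is square integrable against any polynomial weight, all the claims follow by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}
\emph{In this section $s=s_0$, $b=b_0$ and $m=1$, and we write $\op T=\op T_0^\lambda$ and $\op D=\op D_0$.} Thus
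\[
\eta=\sinh(x/4),\qquad z=\cosh^2(x/4),\qquad s''=s-\tfrac54s^{3/2}.
\]
Let $E$ solve \eqref{eq:limit} and put $P=\op TE$. One application of \eqref{eq:Tbound} gives $E\in L^1\cap L^4$. A second shows that $P$ and $E$ are continuous and $O(\ee^{-|x|/2})$. The function $u=-\op YP'\in H^1$ satisfies $u'=E$ and $u-u''=-P'$. Hence
\begin{equation}\label{eq:energy}
\int E\,dx=0,\qquad E-E''=-P'',\qquad\norm u^2+\norm{u'}^2=\ip{\op TE}E.
\end{equation}

\subsection{Growing and stationary modes}
Suppose that $\lambda\in\C_+$ or $\lambda=0$. We use the variational argument familiar from stellar dynamics, compare \cite{GL08}. Let $\Omega=\{e<0\}$ and let $\op Q$ be the orthogonal projection of $L^2(\Omega)$ onto $\ker\op D$. As $vE=\op Du$, for $\lambda\in\C_+$ we have
\[
\ip{\op TE}E=b_0\ip{-\op D^2(\lambda^2-\op D^2)^{-1}u}{u}_{L^2(\Omega)}.
\]
If $\lambda$ is not real, the imaginary part of \eqref{eq:energy} gives $\op Du=0$, and so $E=0$. If $\lambda\ge0$ then $\ip{\op TE}E\le b_0\norm{(1-\op Q)u}_{L^2(\Omega)}^2$, and the inequality is strict when $\lambda>0$ and $E\neq0$. Therefore
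\begin{equation}\label{eq:antonov}
\ip{\op Su}u+b_0\norm{\op Qu}_{L^2(\Omega)}^2\le0,\qquad\op S=-\partial_x^2+1-\tfrac{15}8\sqrt s,
\end{equation}
again strictly in that case.

Since $\op Ss'=0$ and $s'$ has one zero, $\op S$ has exactly one negative eigenvalue, and its kernel is spanned by $s'$. Also $\op Ss=-\frac58s^{3/2}$. Write $u=as+u_1$ with $\int s^{3/2}u_1dx=0$. Then $u_1$ is $\op S$-orthogonal to the negative direction $s$. So $\ip{\op Su_1}{u_1}\ge0$, with equality only for multiples of $s'$. Integrating over trapped velocities,
\[
b_0\int e\,dv=-\tfrac54s^{3/2},\qquad b_0\int e^2dv=s^{5/2}.
\]
Projecting $u$ onto $e\in\ker\op D$ thus gives $b_0\norm{\op Qu}_{L^2(\Omega)}^2\ge\frac{25}{16}|a|^2\int s^{5/2}dx$. The left side of \eqref{eq:antonov} is consequently at least $\frac{15}{16}|a|^2\int s^{5/2}dx+\ip{\op Su_1}{u_1}$. If $E\ne0$, it follows that $\lambda=0$ and that $u$ is a multiple of $s'$.

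\subsection{Oscillating modes}
By conjugation it remains to treat $\lambda=-i\omega$ with $\omega>0$. We show in five steps that $E=0$.

\medskip
\emph{1) Resonant orbits.} Define $\alpha_n>1$ by $\omega\Theta(\alpha_n)=n\pi$. By \eqref{eq:Theta} this is possible for all large $n$, and $\alpha_n\asymp n$. Let $\varphi_n(x)=\sin n\vartheta_x$ on the orbit $\alpha_n$, extended by zero. Plemelj's formula applied to \eqref{eq:series} gives
\[
\im\op T(x,y)=\sum c_n\varphi_n(x)\varphi_n(y),\qquad c_n>0.
\]
As $\ip{\op TE}E$ is real,
\begin{equation}\label{eq:resonance}
\int E\varphi_n\,dx=0\quad\text{for all these }n.
\end{equation}
So only the real part of the kernel acts on $E$. The real and imaginary parts of $E$, and their even and odd parts, are therefore solutions too. We may assume that $E$ is real and $E(-x)=\sigma E(x)$ with $\sigma=\pm1$.

\medskip
\emph{2) Analyticity.} We claim that $E|_{x>0}$, as a function of $z$, extends holomorphically to $\re z>1$ and continuously to $\re z\ge1$, with $|E|\le C|z|^{-1/2}$. In this step constants may depend on $\omega$.

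Let $\Sigma$ be the union of the lines $\varsigma\R$ with $0\le\arg\varsigma\le\pi/4$. Take $\eta,\eta'$ on one such line and put $\eta_*=\max(|\eta|,|\eta'|)$. Let $\alpha$ run along the ray $1+\varsigma^2\R_+$, from $|\alpha-1|=\eta_*^2$ to infinity. The angles $\theta$ that \eqref{eq:j} attaches to $\eta$ and $\eta'$ are real, and they cut $[-\pi/2,\pi/2]$ into three intervals. Let $\tau_1,\tau_0,\tau_2$ be the integrals of $j$ over these intervals, and define
\begin{equation}\label{eq:complexT}
\op T(\eta,\eta')=\frac{2b_0}\lambda\int\frac{\ee^{i\omega\tau_0}(1-\ee^{2i\omega\tau_1})(1-\ee^{2i\omega\tau_2})}{1-\ee^{2i\omega\Theta}}\,\frac{d\alpha}{\alpha^3}.
\end{equation}
For real $\varsigma$ the path passes above the poles $\alpha_n$.

For $\re\alpha\ge1$ and $\im\alpha\ge0$ we have $0\le\arg z\le\arg(\alpha+z)\le\arg\alpha$. Hence
\begin{equation}\label{eq:argj}
\tfrac12\arg\alpha\le\arg j\le\arg\alpha.
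\end{equation}
Moreover $c|\alpha\sin\theta|\le|j|\le C|\alpha|$, and $|\partial_\alpha j|\le C$ by the formula in \eqref{eq:dj}. So the numerator in \eqref{eq:complexT} is bounded by $4$. It vanishes at the start of the path. By \eqref{eq:holder} its $C^{1/4}$ norm on a segment of unit length is at most $C|\alpha|^{1/2}(1+\eta_*^{-1/2})$.

Next, \eqref{eq:argj} gives $\im\Theta\ge c\im\alpha$, so the denominator is small only near the real axis. There $\Theta$ is holomorphic, $|\Theta'|\asymp1$ and $\Theta''$ is bounded. On each segment of bounded length, $(1-\ee^{2i\omega\Theta})^{-1}$ is therefore a uniformly bounded function plus a bounded number of terms with simple real poles and bounded residues.

A partition of unity and the Plemelj-Privalov theorem now show that \eqref{eq:Tbound} holds uniformly on all the lines. They also show that, for real $(t,t')\neq(0,0)$, the function $\op T(\varsigma t,\varsigma t')$ is jointly continuous in $(t,t',\varsigma)$. It is holomorphic in $\varsigma$ for $0<\arg\varsigma<\pi/4$. For real $\varsigma$ it is the boundary value of \eqref{eq:T}, since the poles approach the real axis from below when $\lambda\to-i\omega$ in $\C_+$.

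We define $\op Y$ on each line by its kernel $\frac12\ee^{\mp(x-y)}$, where $x=4\arsinh\eta$. Here $|\ee^x|\asymp\langle\eta\rangle^{\pm4}$ on the two halves of the line, and $|dx|\asymp\langle\eta\rangle^{-1}|d\eta|$. Let $\op K=(1-\op Y)\op T$, acting line by line.

Let $\mathfrak X$ be the space of continuous functions $p$ on $\Sigma$ that are holomorphic in its interior and $o(|\eta|^{-1})$ at infinity, with norm $\sup|\sqrt z\,p|$. Let $\mathfrak X_0$ be the corresponding space of continuous functions on $\R$. On each line, $\op K$ maps bounded sets to equicontinuous families that are uniformly $O(\langle\eta\rangle^{-2})$. It is therefore compact on each line, and in particular on $\mathfrak X_0$. It preserves $\mathfrak X$, because $(\op Kp)(\varsigma t)$ is holomorphic in $\varsigma$. (At $t=0$ this function is constant along rays, hence constant.) By the maximum principle the norm of $\mathfrak X$ is attained on the two boundary lines, so $\op K$ is compact on $\mathfrak X$ as well.

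Restriction $\mathfrak X\to\mathfrak X_0$ is injective. Its range contains the functions $z^{-1/2}(\eta\pm i)^{-n}$, $n\ge1$, so it is dense. By the Fredholm alternative,
\[
\begin{aligned}
\dim\ker(1-\op K)|_{\mathfrak X_0}&=\dim\ker(1-\op K^*)|_{\mathfrak X_0^*}\\
&\le\dim\ker(1-\op K^*)|_{\mathfrak X^*}=\dim\ker(1-\op K)|_{\mathfrak X}.
\end{aligned}
\]
Hence the two kernels coincide and $E\in\mathfrak X$. As $E$ is real, Schwarz reflection proves the claim.

\medskip
\emph{3) From resonant orbits to all trapped orbits.} For $e\in\C\setminus[-1,\infty)$ let
\[
q(x)=\sqrt{-2(e+s(x))},\qquad S(x)=\int_0^x\frac{dy}{q(y)},\qquad\Phi=\int_0^\infty E\,\ee^{-\omega S}dx,
\]
with $\re q>0$. In terms of $z$ and $\alpha=(-e)^{-1/2}$,
\[
dx=\frac{2\,dz}{\sqrt{z(z-1)}},\qquad dS=\sqrt2\,\alpha\sqrt{\frac z{z+\alpha}}\,\frac{dz}{\sqrt{(z-1)(z-\alpha)}}.
\]
Start with $\re\alpha>1$ and $\im\alpha>0$, so that $\im e>0$. By Step 2 we may rotate the path $z\in1+\R_+$ down to $1-i\R_+$. There is no contribution from infinity, where $S=\sqrt2\alpha\log z+O(1)$. The rotated integral defines a holomorphic function $\Phi_+(\alpha)$ on the whole half-plane $\re\alpha>1$.

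This function is bounded. For $\im\alpha\ge0$ we use the real path. For $\im\alpha<0$ we rotate the path back until it meets $\alpha$. Between $1$ and $\alpha$ we then have $dS=ij\,d\theta$, and $\im j\le0$ by the conjugate of \eqref{eq:argj}. Beyond $\alpha$, $dS$ is a positive multiple of $\alpha\sqrt{z/(z+\alpha)}$, whose argument lies between $\frac12(\arg\alpha+\arg z)$ and $\arg\alpha$. In both cases $\re dS\ge0$. So $|\Phi_+|\le\int|E||dx|\le C$.

Put $\Phi_-(\alpha)=\overline{\Phi_+(\bar\alpha)}$. For real $\alpha>1$ let $x_\alpha>0$ be the turning point, and let $\tau(x)=\int_0^xdy/v$. The boundary values of $\Phi$ at $e\pm i0$ are
\begin{equation}\label{eq:Phi}
\Phi_\pm=\int_0^{x_\alpha}E\,\ee^{\mp i\omega\tau}dx+\ee^{\mp i\omega\Theta/2}I,\qquad I=\int_{x_\alpha}^\infty E\,\ee^{-\omega(S(x)-S(x_\alpha))}dx\in\R.
\end{equation}
Since $\varphi_n=\sin(\omega\tau+n\pi/2)$, it follows from \eqref{eq:resonance} that $\Phi_++\sigma\Phi_-$ vanishes at $\alpha_n$, for odd $n$ if $\sigma=1$ and for even $n$ if $\sigma=-1$. The sum of $1/\alpha_n$ over these $n$ diverges. By Blaschke's condition, a bounded holomorphic function on a half-plane with such zeros vanishes identically. Hence
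\begin{equation}\label{eq:all}
\Phi_++\sigma\Phi_-=0\qquad\text{for all }\alpha>1.
\end{equation}

\medskip
\emph{4) Representation by passing orbits.} For $x\ge0$ and $e\in\C\setminus[-1,\infty)$ define
\[
\xi(x,e)=\frac1{2\omega q(x)}\int_\R\ee^{-\omega\operatorname{sgn}(x-y)(S(x)-S(y))}E(y)\,dy.
\]
This is holomorphic in $e$, and $|\xi|\le C|e+s(x)|^{-1/2}$. We check that it has no jump across $(-1,0)$. If $x<x_\alpha$, we write
\[
2\omega q\xi=-2\int_0^x\sinh\big(\omega(S(x)-S(y))\big)E(y)\,dy+\big(\ee^{\omega S(x)}+\sigma\ee^{-\omega S(x)}\big)\Phi.
\]
Across the cut $q$ and $S$ change sign, and $\Phi$ is multiplied by $-\sigma$ by \eqref{eq:all}. So $\xi$ is unchanged. If $x\ge x_\alpha$, only the range $y<x_\alpha$ can produce a jump. Its contribution to $2\omega q\xi$ is $\ee^{-\omega(S(x)-S(x_\alpha))}$ times
\[
\ee^{\mp i\omega\Theta/2}\Big(\int_0^{x_\alpha}E\,\ee^{\pm i\omega\tau}dy+\sigma\Phi_\pm\Big)=-I,
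\]
by \eqref{eq:Phi} and \eqref{eq:all}. Again there is no jump. The singularities at $e=-1$ and $e=-s(x)$ are removable, so $\xi(x,\cdot)$ is holomorphic in $\C\setminus[0,\infty)$.

The last computation also shows that $q\xi=0$ at $x=x_\alpha$. On the orbit, $v\xi$ solves $(\omega^2+\partial_\tau^2)(v\xi)=vE$. Hence $\int G_e(x,y)E(y)\,dy=-v\xi$ for nonresonant $e<0$, and
\begin{equation}\label{eq:Pxi}
P(x)=-2b_0\int_{-s(x)}^0v\,\xi(x,e)\,de.
\end{equation}
The exchange of the principal values with the integral in $y$ is justified by the H\"older bounds of Step 2.

For $e>0$ the jump of $\xi$ is $iW/(\omega v)$, where
\[
W(x,e)=\int\cos\big(\omega(\tau(x)-\tau(y))\big)E(y)\,dy.
\]
If $\sigma=1$, then $W=A(e)\cos\omega\tau(x)$ with $A(e)=\int E\cos\omega\tau\,dy$. If $\sigma=-1$, the same holds with sines. In both cases $W=O(1/e)$ as $e\to\infty$, because $\int E\,dx=0$. By Cauchy's formula,
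\begin{equation}\label{eq:cauchy}
\xi(x,e)=\frac1{2\pi\omega}\int_0^\infty\frac{W(x,e')}{\sqrt{2(e'+s)}}\,\frac{de'}{e'-e}.
\end{equation}
Define
\[
Z(x)=\frac1{2\pi\omega}\int_0^\infty\frac{W}{v}\,de,\qquad H(x)=\int_0^\infty W\arsinh\sqrt{s/e}\;de.
\]
Then $Z=-\lim_{e\to-\infty}e\,\xi=-\frac14\int|x-y|E(y)\,dy$, and so $E=-2Z''$. Inserting \eqref{eq:cauchy} into \eqref{eq:Pxi} gives
\[
P=4b_0\sqrt{2s}\,Z-\frac{2b_0}{\pi\omega}H.
\]
By \eqref{eq:energy}, $P-2Z+2Z''$ is an affine function. Therefore
\begin{equation}\label{eq:relation}
H\text{ is a linear combination of }Z,\ Z'',\ \sqrt s\,Z,\ 1\text{ and }x.
\end{equation}

\medskip
\emph{5) The pole of the potential.} Near the segment $i[0,2\pi)$ we have $\re s>0$. So $Z$ and $H$ are holomorphic there and \eqref{eq:relation} persists. On the segment put $r=\cosh(x/4)\in(0,1]$. This is a holomorphic coordinate near $x=2\pi i$, and $s=r^{-4}$. Put also $e=\rho^{-4}$. Then $\tau=i(T(1,\rho)-T(r,\rho))$, where
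\[
T(r,\rho)=2\sqrt2\int_0^r\frac{\rho^2t^2\,dt}{\sqrt{t^4+\rho^4}\sqrt{1-t^2}},
\]
and
\[
\frac1v=\frac{r^2\rho^2}{\sqrt{2(r^4+\rho^4)}},\qquad\sqrt{s/e}=\frac{\rho^2}{r^2},\qquad|de|=4\rho^{-5}d\rho.
\]

The function $T(1,\rho)=\sqrt2\pi\rho^2+O(\rho^3)$ is a convergent power series in $\rho$. To see this, split its integral at $t=2\rho$ and $t=1/2$. The outer pieces are holomorphic in $\rho$, the first after rescaling $t$. In the middle piece the integrand is $\rho^2$ times a series in $(\rho/t)^4$ and $t^2$. Only even powers of $t$ occur, so integration produces no logarithm.

As $E$ decays exponentially, $A$ is real analytic for $e>0$ and is a convergent series in $\rho$ near $\rho=0$. If $\sigma=1$, it is a series in $\rho^4$ without constant term. If $\sigma=-1$, it is $\rho^2$ times a series in $\rho^4$. Moreover,
\[
T(r,\rho)=2\sqrt2\,\rho^3\int_0^{r/\rho}\frac{t^2\,dt}{\sqrt{1+t^4}\sqrt{1-\rho^2t^2}}.
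\]
Consequently, for some $\rho_0>0$,
\begin{equation}\label{eq:W}
W=\sum_{j,k\ge0}W_{jk}\,\rho^j(r/\rho)^k,
\end{equation}
where the double series converges absolutely for $|\rho|<2\rho_0$ and $|r/\rho|<1$.

We now let $r\to0$, and split the integrals defining $Z$ and $H$ into three parts. Below, ``meromorphic'' means meromorphic at $r=0$.
\begin{itemize}
\item For $\rho\le2r$ substitute $\rho=ry$. Then $W$ is holomorphic in $r$ and $O(y^4)$, while $1/v$ and $\arsinh y^2$ are holomorphic in $r$ and $O(y^2)$. Both contributions are meromorphic.
\item For $\rho\ge\rho_0$ the functions $W$ and $1/v$ are bounded and holomorphic in $r$. Also $\arsinh(\rho^2/r^2)$ equals $2\log(\rho/r)$ plus a power series in $r/\rho$ with radius of convergence $1$. This range produces at most one factor $\log r$.
\item For $2r\le\rho\le\rho_0$ we integrate term by term. In $Z$ there is at most one factor $\log r$. In $H$ a factor $\log^2r$ arises precisely from the integrals $\int\rho^{-1}\log(\rho/r)\,d\rho$, that is, from the terms of \eqref{eq:W} with $j=k+4$.
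\end{itemize}
Thus, with meromorphic $Z_0,Z_1,H_0,H_1$,
\[
Z=Z_0+Z_1\log r,\qquad H=H_0+H_1\log r+4\log^2r\sum_kW_{k+4,k}\,r^k.
\]
The powers of $\log r$ are linearly independent over meromorphic functions. So \eqref{eq:relation} forces
\begin{equation}\label{eq:vanish}
W_{k+4,k}=0\qquad\text{for every }k\ge0.
\end{equation}

Suppose that $A\not\equiv0$. Since $T(r,\rho)$ is odd in $r$, the part of \eqref{eq:W} that is even in $r$ equals $B(\rho)\cosh\omega T(r,\rho)$. Here $B=A\cosh\omega T(1,\rho)$ if $\sigma=1$, and $B=iA\sinh\omega T(1,\rho)$ if $\sigma=-1$. In both cases $B=\beta\rho^{4n}(1+O(\rho))$ for some $\beta\ne0$ and some integer $n\ge1$. With $y=r/\rho$ fixed,
\[
B\cosh\omega T=B(\rho)+4\beta\omega^2\rho^{4n+6}\Big(\int_0^y\frac{t^2\,dt}{\sqrt{1+t^4}}\Big)^2+O(\rho^{4n+7}).
\]
The integral is $y^3$ times a series in $-y^4$ all of whose coefficients are positive. So its square contains each of $y^6,y^{10},y^{14},\dots$ with a nonzero coefficient. In particular $W_{4n+6,4n+2}\ne0$, which contradicts \eqref{eq:vanish}.

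Hence $A\equiv0$. Then $Z=0$ and $E=-2Z''=0$. This completes the proof of Theorem \ref{thm:limit}.\qed

\section{Positive amplitude: proof of Theorem \ref{thm:main}}\label{sec:proof}
Both parts of the theorem rest on one estimate, in which
\[
\Gamma(\lambda)=1+|\lambda|^{-1/2}+|\eps^2\lambda^2+1|^{-5/8}.
\]

\begin{proposition}\label{prop:estimate}
Let $\delta$ be sufficiently small. Suppose that $\lambda\in\C_+$, $E\in L^2$, and $\op M^\lambda E=F$ with $\jx^2F\in L^2$. Write $E=Xs''+R$ with $\int Rs''dx=0$. Then
\[
\frac{|\lambda|^2}{1+|\lambda|^2}|X|+\norm{\jx^{-1}R}\le C\,\Gamma(\lambda)\norm{\jx^2F}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here the hole is fixed, and constants may depend on it.

\emph{1) Spectral stability.} Taking $F=0$ in Proposition \ref{prop:estimate} shows that $\op M^\lambda$ is injective for $\lambda\in\C_+$. By Lemma \ref{lem:basic} it is invertible, and by \eqref{eq:resolvent} $\C_+$ lies in the resolvent set of $\op L$. The map $f(x,v)\mapsto f(x,-v)$ conjugates $\op L$ to $-\op L$, so the spectrum is imaginary. By \eqref{eq:M}, $\op M^\lambda-1$ has norm at most $C/(|\lambda|\re\lambda)$. So $(\op M^\lambda)^{-1}$ and $(\lambda-\op L)^{-1}$ are bounded on each half-plane $\re\lambda\ge\nu>0$. The Gearhart-Pr\"uss theorem \cite{Pr} states that on a Hilbert space such a resolvent bound implies $\norm{\ee^{t\op L}}\le C_\nu\ee^{\nu t}$ for $t\ge0$.

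\emph{2) Damping.} We may replace $E$ by the total field $E+F$, which agrees with $E$ for large $t$. Denote Laplace transforms in time by a tilde. The transform of the total field is $(\op M^\lambda)^{-1}\tilde F(\lambda)$, and $\norm{\jx^2\tilde F(\lambda)}$ decreases faster than any power of $|\lambda|$ in $\C_+$. By Proposition \ref{prop:estimate}, the holomorphic function $(\lambda^2\tilde X,\jx^{-1}\tilde R)$, with values in $\C\oplus L^2$, is bounded at $\lambda=\nu+i\omega$ by $C\Gamma(i\omega)\langle\omega\rangle^{-2}$. This bound is independent of $\nu>0$ and lies in $L^1\cap L^{3/2}(d\omega)$. By Fatou's theorem on boundary values and dominated convergence, we may move the inversion integral to the imaginary axis. The Riemann-Lebesgue lemma and the Hausdorff-Young inequality now give the two assertions.
\end{proof}

It remains to prove the estimate.

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
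\emph{1) Near the plasma frequency.} Let $h\le h_0$ and put $Q=\op A^\lambda E=F-(\op V^\lambda-\op T^\lambda)E$. Here $|\lambda|\asymp1/\eps\to\infty$, so Lemmas \ref{lem:passing}(2) and \ref{lem:trapped} give
\[
\norm{\jx^2Q}\le\norm{\jx^2F}+o(1)\norm{\jx^{-1}E}.
\]
For fixed $\lambda$ the symbol $1/d$ and its derivative are bounded. So $\widehat E\in H^1$ and $E\in L^1$. We may therefore integrate \eqref{eq:kohn} against $E$. By symmetry of the kernel,
\[
(\lambda^2+\eps^{-2})\int E\,dx=\int(\lambda^2-s'')F\,dx.
\]
Since $d(0,\zeta)=\lambda^{-2}(\lambda^2+\eps^{-2})$, this says that
\[
\int Q\,dx=\int(1-\lambda^{-2}s'')F\,dx.
\]
Thus the integral of $Q$ is controlled by $F$ alone. Split $Q$ into a multiple of a fixed bump function and a function with zero integral. Lemma \ref{lem:hom}(2) yields
\[
\norm{\jx^{-1}E}\le Ch^{-5/4}\norm{\jx^2F}+o(1)\norm{\jx^{-1}E}.
\]
We absorb the last term. As $|X|\le C\norm{\jx^{-1}E}$, the estimate follows in this range.

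\emph{2) Away from the plasma frequency.} We claim that for small $\delta$, $h\ge h_0$ and all $E\in L^2$,
\begin{equation}\label{eq:apriori}
\norm E_\zeta\le C\Big(\norm{\op M^\lambda E}_\zeta^*+\Big|\int Es''dx\Big|\Big).
\end{equation}
We claim further that, given $\lambda_0>0$, the last term may be omitted for $|\lambda|\ge\lambda_0$, if $C$ and $\delta$ are allowed to depend on $\lambda_0$.

If one of the claims fails, there are holes with $\delta_n\to0$, points $\lambda_n$, and functions $E_n$ with $\norm{E_n}_{\zeta_n}=1$, for which the terms on the right side tend to zero. Along a subsequence, $\lambda_n\to\lambda\in\overline\C_+$ and $E_n\rightharpoonup E$ in $L^2$. By Lemma \ref{lem:trapped} and compactness, $\op T^{\lambda_n}E_n\to\op T_0^\lambda E$ in $L^2$. By Lemmas \ref{lem:hom}(1) and \ref{lem:passing}(1),
\[
\norm{E_n-(\op A^{\lambda_n})^{-1}\op T^{\lambda_n}E_n}_{\zeta_n}\to0.
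\]
In particular $1\le C\norm{\op T_0^\lambda E}$, so that $E\ne0$ and $\lambda\neq\infty$. Then $\zeta_n\to0$, and the strong convergence in Lemma \ref{lem:hom}(1) shows that $E$ solves \eqref{eq:limit}. By Theorem \ref{thm:limit}, $\lambda=0$ and $E$ is a multiple of $s_0''$. This contradicts $\int Es_0''dx=0$ in the first case, and $|\lambda|\ge\lambda_0$ in the second. Both claims are proved. The second gives the proposition for $h\ge h_0$ and $|\lambda|\ge\lambda_0$.

\emph{3) Near zero frequency.} Let $|\lambda|\le\lambda_0$ and put $\ell=(\op V^\lambda-\op T^\lambda)1$. Since $\op A^\lambda1=1+\zeta^{-2}$, the identity \eqref{eq:kohn} becomes
\begin{equation}\label{eq:shift}
\op M^\lambda s''=\lambda^2\ell.
\end{equation}
By Lemmas \ref{lem:passing}(3) and \ref{lem:trapped}, $\norm\ell_\zeta^*\le C|\lambda|^{-1/2}$. Moreover $\int s''\op V^\lambda1\,dx=-\int s'(\op V^\lambda1)'dx=O(\eps)$. From $\op D_0^2v=vs_0''$ we get
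\[
\op T_0^0s_0''=-b_0\int_{v^2<2s_0}v^2dv=-\tfrac54s_0^{3/2}.
\]
By symmetry of the kernel it follows that
\begin{equation}\label{eq:mass}
\int\ell s''dx\to\frac54\int s_0^{3/2}dx>0\qquad\text{as }(\delta,\lambda)\to0.
\end{equation}
Now $\op M^\lambda R=F-X\lambda^2\ell$. So \eqref{eq:apriori}, whose constant does not depend on $\lambda_0$, gives
\begin{equation}\label{eq:R}
\norm R_\zeta\le C\big(\norm F+|\lambda|^{3/2}|X|\big).
\end{equation}
Integrating \eqref{eq:shift} against $E$ gives
\[
\int Fs''dx=\lambda^2\Big(X\int\ell s''dx+\int\ell R\,dx\Big).
\]
By \eqref{eq:mass} and \eqref{eq:R}, this implies $|X|\le C|\lambda|^{-2}\norm F+C|\lambda||X|$. We fix $\lambda_0$ so small that the last term can be absorbed, and then fix $\delta$. We obtain $|\lambda|^2|X|\le C\norm F$, and \eqref{eq:R} gives $\norm R\le C|\lambda|^{-1/2}\norm F$.
\end{proof}

\section{An application: Schamel's holes}\label{sec:application}
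We finally verify that the classical family \eqref{eq:schamel} falls within our assumptions.

\begin{corollary}
For every sufficiently small $\psi>0$ there is an electron hole of amplitude $\psi$ with the distribution \eqref{eq:schamel}, where
\[
\gamma=\Big(\frac{15\sqrt\pi}{16}+o(1)\Big)\psi^{-1/2}\qquad\text{as }\psi\to0.
\]
Both conclusions of Theorem \ref{thm:main} hold for it.
\end{corollary}
\begin{proof}
In the units of Section \ref{sec:prelim}, \eqref{eq:schamel} corresponds to $b(e)=B\exp(\sqrt{2\pi}B\eps e)$ with $B=\gamma\eps/\sqrt{2\pi}$. By \eqref{eq:Pi}, for small $\eps$ the number $\Pi(1)$ changes sign as $B$ runs from $b_0/2$ to $2b_0$. Choose $B$ with $\Pi(1)=0$. Then $B\to b_0$, which is the stated behaviour of $\gamma$, and $\Pi\to1-t$ in $C^1$. So $\Pi$ is positive on $[0,1)$ and has a simple zero at $1$. The solution of $s''=N(s)$ with $s(0)=1$ and $s'(0)=0$ is therefore even and decreases to zero. It defines a hole satisfying (i) and (ii). Condition (iii) holds for small $\psi$, because $\psi^j|\mu^{(j+1)}|\le(\gamma\psi)^j\mu'(0^-)$ and $\gamma\psi=O(\sqrt\psi)$.
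\end{proof}

\end{document}
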